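\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}

\title[Multiplicities in the strong monodromy conjecture]{On the Multiplicities in the Strong Monodromy Conjecture for Hyperplane Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

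\begin{document}

\begin{abstract}
We prove that, for any hyperplane arrangement, the order of a pole of the motivic or topological zeta function is at most its multiplicity as a root of the Bernstein--Sato polynomial. We also determine the roots of this polynomial in $[-1,0)$, and compute it completely for reflection arrangements, which proves a conjecture of Bapat and Walters. For free arrangements, on the other hand, we show that it is not determined by the intersection lattice. The main tool is the explicit inversion of a shift operator between logarithmic de Rham complexes at resonant exponents.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $f$ be a non--constant polynomial on $V=\C^n$, and $\D$ the algebra of differential operators on $V$. The Bernstein--Sato polynomial, or $b$--function, of $f$ is the monic polynomial $b_f(s)$ of least degree such that
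\[b_f(s)f^s\in\D[s]f^{s+1}.\]
Its roots are negative rational numbers \cite{Ka}. We write $\mu_f(\alpha)$ for the multiplicity of $-\alpha$ as a root of $b_f$.

The motivic zeta function $Z_f(T)$ is the series whose $j$th coefficient is the motivic measure of the set of arcs in $V$ along which $f$ has order $j$ \cite{DL2}. It specialises to Igusa's $p$--adic zeta functions, and to the topological zeta function $Z_f^{\rm top}(s)\in\Q(s)$ of \cite{DL1}.

\subsection{}\label{conj}

The strong monodromy conjecture of Igusa and Denef--Loeser predicts that the poles of these functions are roots of $b_f$. In its most precise form, it also bounds the order of each pole by the multiplicity of the corresponding root \cite{DL1}.

\begin{conjecture}
The product $b_f(s)\,Z_f^{\rm top}(s)$ is a polynomial.
\end{conjecture}

This paper deals with the case where $f$ is an \emph{arrangement}, that is, a product of polynomials of degree one, possibly repeated.

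\subsection{Previous results}

Conjecture \ref{conj} holds for reduced plane curves by Loeser \cite{Lo}. For arrangements, Budur, Musta\c t\u a and Teitler \cite{BMT} reduced the statement without multiplicities to the \emph{$n/d$--conjecture}: if $f$ is central, essential and indecomposable of degree $d$, then $b_f(-n/d)=0$. Special cases were obtained in \cite{BSY,Wa,BW2,Ba,SZ,XY}. The general case was proved in 2026 by Davis and Yang \cite{DY} and by Wu \cite{Wu2}. Every pole is therefore known to be a root. The reduction in \cite{BMT} treats one divisor of a resolution at a time, and gives no information on multiplicities. To our knowledge, Conjecture \ref{conj} has remained open for arrangements.

As for $b_f$ itself, Saito showed that $\mu_f(1)=n$ if $f$ is reduced, central and essential \cite{Sa}, and Walther that the set of roots is not determined by the intersection lattice \cite{Wa}. That set is, however, combinatorial for free arrangements \cite{Ma,Ba,Wu1}, and so is its part in $[-1,0)$ for tame ones \cite{Ba}. Opdam used his shift operators to compute the $b$--function of the discriminant on $V/W$, for $W$ a Weyl group \cite{Op}. For the reflection arrangement on $V$, Bapat and Walters conjectured a formula in type $\mathsf A$ \cite{BW1}.

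\subsection{Orders of poles}\label{i:zeta}

If $f$ is an arrangement, $Z_f$ lies in $\Z[q^{\pm1}][[T]]$, where $q$ is the class of the affine line. Our main result is the following (Thm. \ref{th:zeta}).

\begin{theorem}
For any arrangement $f$, there is an integer $N>0$ such that
\begin{equation}\label{eq:main}
Z_f(T)\prod_{0<\alpha\leq1}\left(1-q^{-N\alpha}T^N\right)^{\mu_f(\alpha)}\in\Z[q^{\pm1},T].
\end{equation}
In particular, Conjecture \ref{conj} holds for $f$. The same is true of the local zeta functions and $b$--functions at any point.
\end{theorem}

Specialising $q$ gives the same bound for Igusa's zeta function, with trivial character, at the primes of good reduction.

\subsection{Roots in $[-1,0)$}\label{i:bounds}

Let $f=\prod_{e\in E}l_e^{m_e}$, where the $l_e$ are linear forms. A pair of flats $Y'\subset Y\subset E$ determines a minor $Y/Y'$, of rank $r(Y)-r(Y')$ and degree $m(Y)-m(Y')$ (see \ref{ss:flats}). For $\alpha\in\Q$, call this minor \emph{$\alpha$--admissible} if it is connected and
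\[\alpha\left(m(Y)-m(Y')\right)-\left(r(Y)-r(Y')\right)\in\Z_{\geq0}.\]
A flat $Y$ is $\alpha$--admissible if $Y/\emptyset$ is. Define two integers as follows.
\begin{itemize}
\item $\ell_-(\alpha)$ is the largest $k$ for which there are flats $\emptyset=Y_0\subsetneq\dots\subsetneq Y_k$ with all $Y_i/Y_{i-1}$ $\alpha$--admissible.
\item $\ell_+(\alpha)$ is the largest size of a nested set of $\alpha$--admissible flats.
\end{itemize}
Theorem \ref{i:zeta} rests on the lower bound below (Thm. \ref{th:lower}). The upper bound follows from the method of Kashiwara and Lichtin (Prop. \ref{pr:upper}).

\begin{theorem}
For any rational $0<\alpha\leq1$,
\[\ell_-(\alpha)\leq\mu_f(\alpha)\leq\ell_+(\alpha).\]
In particular, the roots of $b_f$ in $[-1,0)$ are the numbers $-j/m(Y)$, where $Y$ is a connected flat and $r(Y)\leq j\leq m(Y)$ is an integer.
\end{theorem}

The case $k=1$, $j=r(Y)$ of the lower bound is the theorem of \cite{DY,Wu2}. It is not used in our proof.

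\subsection{Reflection arrangements and free arrangements}\label{i:refl}

The two bounds coincide for reflection arrangements, which leads to the following (Thm. \ref{th:refl}).

\begin{theorem}
Let $f$ be the reduced equation of the reflecting hyperplanes of a finite complex reflection group. Then,
\begin{equation}\label{eq:refl}
b_f(s)=\underset{\cS}{\lcm}\ \prod_{Y\in\cS}\ \prod_{j=r(Y)}^{2|Y|-r(Y)}\left(s+\frac{j}{|Y|}\right),
\end{equation}
where $\cS$ ranges over the nested sets of connected flats.
\end{theorem}

For symmetric groups, this is the conjecture of \cite{BW1}. No formula of this kind exists for all free arrangements. We exhibit two supersolvable arrangements with the same intersection lattice such that $\mu_f(1/5)$ is $1$ for the first and $2$ for the second (Thm. \ref{th:example}). In particular, the bounds in Theorem \ref{i:bounds} cannot be replaced by a combinatorial equality.

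\subsection{Resonance and shifting}

Our use of shift operators parallels that of Toledano Laredo and Walters \cite{TW}. They study the trigonometric KZ connection at resonant parameters by means of two families of shift operators, each invertible away from explicit hyperplanes.

Here, the connection has rank one and exponents $a\in\C^E$, and there are again two kinds of shifts. The first is $s\mapsto s+1$, which is invertible away from the roots of $b_f$. The second changes by one the order of pole allowed along a boundary divisor, and is invertible when the residue along that divisor is non--zero. A chain of $k$ flats singles out a resonant divisor $Z$. We invert the shift along $Z$ explicitly, and find a pole of order at most $k$. The invertible shifts then show that the order of this pole is a lower bound for $\mu_f(\alpha)$.

To see that the order is exactly $k$, we pass to a symbol of the leading coefficient which is independent of the exponents. It can then be computed at a generic point of a face of the matroid polytope, where Hodge theory applies. The idea of moving the exponents to the log canonical range, and of using positivity or Hodge theory there, comes from the work on the $n/d$--conjecture \cite{SZ,XY,DY}.

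\subsection{Outline of the paper}

Section \ref{se:arr} fixes notation and proves the upper bound. Section \ref{se:shift} describes the shift operators, and Section \ref{se:unitary} studies them at unitary exponents. The lower bound is proved in Section \ref{se:lower}, and applied to zeta functions in Section \ref{se:zeta} and to reflection arrangements in Section \ref{se:refl}. Section \ref{se:example} contains the supersolvable example.

\section{Arrangements and their $b$--functions}\label{se:arr}

This section recalls some matroid terminology, and the upper bound for $b_f$ provided by a resolution.

\subsection{Flats and minors}\label{ss:flats}

Let $\{l_e\}_{e\in E}$ be non--zero linear forms on $V$, $m\in\Z_{>0}^E$, and $f=\prod l_e^{m_e}$. For $Y\subset E$, let $V_Y$ be the common kernel of $\{l_e\}_{e\in Y}$, and $r(Y)$ its codimension. For any vector $a$ indexed by $E$, set $a(Y)=\sum_{e\in Y}a_e$.

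A subset $Y$ is a \emph{flat} if it contains every $e$ such that $l_e$ vanishes on $V_Y$. If $Y'\subset Y$ are flats, the \emph{minor} $Y/Y'$ is the family of the restrictions of $\{l_e\}_{e\in Y\setminus Y'}$ to $V_{Y'}$. A non--empty family is \emph{connected} if it has no partition into two non--empty subfamilies whose ranks add up to its own. A set of connected flats is \emph{nested} if the union of any pairwise incomparable members is a flat having these members as its connected components.

Near a generic point of $V_Y$, $f$ is a unit multiple of $f_Y=\prod_{e\in Y}l_e^{m_e}$. The local $b$--function of $f$ there is therefore that of $f_Y$ on $V/V_Y$, and it divides $b_f$. Similarly, a non--central arrangement is a unit multiple of a central one near each point.

\subsection{The upper bound \cite{Ka,Li}}\label{pr:upper}

\begin{proposition}
If $0<\alpha\leq1$, then $\mu_f(\alpha)\leq\ell_+(\alpha)$.
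\end{proposition}

\begin{proof}
We recall the argument, in order to keep track of multiplicities. Let $\pi:X'\to V$ be the minimal wonderful model \cite{DP}. The components of $\{f\circ\pi=0\}$ cross normally, are labelled by the connected flats, and meet according to nested sets. Along the component labelled by $Y$, $f$ and $\pi^*dx$ vanish to orders $m(Y)$ and $r(Y)-1$.

Consider the right $\D_{X'}[s]$--modules $\cM_i$ generated by $f^{s+i}\pi^*dx$. In analytic coordinates in which $f$ is a monomial, one finds that $\beta(s+i)\cM_i\subset\cM_{i+1}$, where
\[\beta(s)=\underset{\cS\text{ nested}}{\lcm}\ \prod_{Y\in\cS}\prod_{j=0}^{m(Y)-1}\left(m(Y)s+r(Y)+j\right).\]
Let $\cP_i$ be the image of $\cH^0\pi_+\cM_i$ in $\Omega^n_V[f^{-1},s]f^s$ under restriction to $\{f\neq0\}$. It contains the global sections of $\cM_i$, and is coherent over $\D[s]$ since $\pi$ is proper. Hence $\cP_0\subset f^{s-N}dx\cdot\D[s]$ for some $N$. Replacing $s$ by $s+N+1$ gives $\cP_{N+1}\subset f^{s+1}dx\cdot\D[s]$, so that $b_f$ divides $\beta(s)\cdots\beta(s+N)$. Only the first factor can vanish at $-\alpha$, and it does so to order $\ell_+(\alpha)$.
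\end{proof}

\section{Shift operators}\label{se:shift}

In this section, we assume that $r(E)=n$. We define the shift operators, and compute their inverses on the volume form.

\subsection{A compactification}\label{ss:X}

Choose a linear form $\xi$ whose restriction to each non--zero $V_Y$ is non--zero, and set
\[g=1-\xi\qquad\text{and}\qquad U=\{x\in V\,|\,f(x)g(x)\neq0\}.\]
Let $X$ be obtained from $\mathbb P^n\supset V$ by blowing up the strict transforms of the closures of the $V_Y$, for all non--empty flats $Y$, in order of increasing dimension \cite{DP}. The hyperplane $\{g=0\}$, the hyperplane at infinity, and their intersection are transversal to these closures. Thus,
\[D=X\setminus U=\sum_{Y\neq\emptyset}D_Y+D_g+D_\infty\]
has simple normal crossings. A set of divisors $D_Y$ has a common point if and only if the corresponding flats form a chain.

Let $R$ be a commutative $\C$--algebra. For $a\in R^E$, set
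\[\Phi_a=g^{-1/2}\prod_{e\in E}l_e^{-a_e}\qquad\text{and}\qquad\nabla_a=d+d\log\Phi_a.\]
The orders of $\Phi_a$, and of $dx=dx_1\wedge\dots\wedge dx_n$ as a section of $\Omega_X^n(\log D)$, are as follows:
\begin{equation}\label{eq:orders}
\begin{array}{c|ccc}
&D_Y&D_g&D_\infty\\\hline
\Phi_a&-a(Y)&-1/2&a(E)+1/2\\
dx&r(Y)&1&-n
\end{array}
\end{equation}

\subsection{Logarithmic complexes}

For any integral divisor $B=\sum B_CC$ supported on $D$, consider the complex of Zariski sheaves
\[K(B,a)=\left(\Omega_X^\bullet(\log D)(B)\otimes_\C R,\ \nabla_a\right).\]
Its \emph{residue} along a component $C$ of $D$ is
\[\varrho_C=\ord_C\Phi_a-B_C\in R.\]
We denote by $F^pK(B,a)$ the subcomplex of forms of degree at least $p$.

\subsection{Elementary shifts}\label{le:shift}

We call the inclusion $K(B-C,a)\to K(B,a)$ the \emph{shift} along $C$. If $z$ is a local equation of $C$, the vector field $z\partial_z$ restricts to a canonical section of $T_X(-\log D)|_C$. Let $\iota_C$ be the contraction with this section. The following criterion is classical (see \cite[\S2]{EV}).

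\begin{lemma}
On $K(B,a)|_C=K(B,a)/K(B-C,a)$,
\begin{equation}\label{eq:cartan}
\nabla_a\iota_C+\iota_C\nabla_a=\varrho_C.
\end{equation}
In particular, the shift along $C$ is a quasi--isomorphism if $\varrho_C$ is invertible in $R$.
\end{lemma}

\begin{proof}
The left--hand side is the Lie derivative along $z\partial_z$, conjugated by $\Phi_a$. On a logarithmic form multiplied by $z^{-B_C}$, it acts as $\ord_C\Phi_a-B_C$ modulo $z$.
\end{proof}

\subsection{Iterated residues}\label{ss:res}

Let $Z$ be a sum of distinct divisors $D_Y$, no $k+1$ of which meet, and assume that $dx$ is a section of $\Omega^n_X(\log D)(B)$. Order the components of $Z$. For a set $I=\{C_1<\dots<C_i\}$ of components, put
\[Z_I=C_1\cap\dots\cap C_i\qquad\text{and}\qquad m_I=\prod_{C\in I}\ord_Cf>0,\]
with $Z_\emptyset=X$. The Mayer--Vietoris resolution of $\mathcal O_X(-Z)$ gives a resolution $A^{\bullet,p}$ of each term of $K(B-Z,a)$, where
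\[A^{i,p}=\bigoplus_{|I|=i}\Omega^p_X(\log D)(B)|_{Z_I}\otimes R,\qquad0\leq i\leq k.\]
Its differential $\delta$ is the alternating sum of the restriction maps. Since $\nabla_a$ preserves the ideals of the $Z_I$, it acts on $A$, and $K(B-Z,a)$ is quasi--isomorphic to $\Tot A$ with the differential $\delta+(-1)^i\nabla_a$. The projection onto $A^{0,\bullet}$ then represents the shift $K(B-Z,a)\to K(B,a)$.

Define global sections $\omega^{(i)}=(\omega_I)_{|I|=i}$ of $A^{i,n-i}$ by
\[\omega_I=m_I^{-1}\,\iota_{C_1}\cdots\iota_{C_i}\left(dx|_{Z_I}\right).\]
Since $A^{k+1,\bullet}=0$, the section $\omega^{(k)}$ is $\delta$--closed. It therefore defines a class
\begin{equation}\label{eq:symbol}
c\in H^k\left(X,\Omega_X^{n-k}(\log D)(B-Z)\right),
\end{equation}
which we call the \emph{symbol}. Its definition does not involve the exponents $a$.

\subsection{Inverting a resonant shift}\label{pr:invert}

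Let $a\in\C^E$ be such that $K(B,a)$ has zero residue along every component of $Z$. Let $R=\C[\sigma]_{(\sigma)}$ be the local ring of the affine line at $0$.

\begin{proposition}
The section $\omega^{(k)}$ defines a class $\eta_a\in\HH^n(X,K(B-Z,a))$. Moreover, there is an element
\[\eta\in\HH^n(X,K(B-Z,a-\sigma m))\]
which reduces to $\pm\eta_a$ modulo $\sigma$, and which the shift along $Z$ maps to the class of $\sigma^kdx$.
\end{proposition}

\begin{proof}
The residue of $K(B,a-\sigma m)$ along $C\subset Z$ is $\sigma\ord_Cf$. The form $dx$ is closed, being of top degree, so \eqref{eq:cartan} gives
\[\nabla_{a-\sigma m}\,\omega_I=\sigma\sum_{j=1}^i(-1)^{j-1}\omega_{I\setminus C_j}|_{Z_I}.\]
In other words, $\nabla_{a-\sigma m}\,\omega^{(i)}=\sigma\,\delta\omega^{(i-1)}$. It follows that
\[\sum_{i=0}^k(-1)^{i(i-1)/2}\,\sigma^{k-i}\,\omega^{(i)}\]
is a cocycle of $\Tot A$. Its component in $A^{0,n}$ is $\sigma^kdx$, and its value at $\sigma=0$ is $\pm\omega^{(k)}$.
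\end{proof}

The cocycle $\omega^{(k)}$ consists of forms of degree $n-k$. Thus, $\eta_a$ is the image of a class
\begin{equation}\label{eq:lift}
\widetilde\eta_a\in\HH^n\left(X,F^{n-k}K(B-Z,a)\right),
\end{equation}
whose reduction modulo $F^{n-k+1}$ is the symbol $c$.

\section{Unitary exponents}\label{se:unitary}

We continue to assume that $r(E)=n$, and fix a chain of flats
\[\emptyset=Y_0\subsetneq Y_1\subsetneq\dots\subsetneq Y_k=E\]
whose minors $Y_i/Y_{i-1}$ are connected. In this section, we attach divisors $B$ and $Z$ to this chain, and show that the corresponding symbol is non--zero.

\subsection{Choice of exponents}\label{le:a0}

Call the sets $Y_i\setminus Y_{i-1}$ \emph{blocks}, and consider the affine space
\[\Pi=\{a\in\C^E\,|\,a(Y_i)=r(Y_i)\text{ for }1\leq i\leq k\}.\]
If a flat $Y$ is a union of blocks, $a(Y)$ is a constant integer on $\Pi$. Otherwise, it is not constant.

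\begin{lemma}
There is a rational point $a^0\in\Pi$ such that, for every flat $Y$,
\begin{enumerate}
\item $a^0(Y)\leq r(Y)$;
\item $a^0(Y)\in\Z$ only if $Y$ is a union of blocks.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_i$ be the convex hull of the indicator vectors of the bases of $Y_i/Y_{i-1}$. Since this minor is connected, $P_i$ has dimension $|Y_i\setminus Y_{i-1}|-1$ \cite[\S2]{FS}. Thus, $\prod P_i$ is a rational polytope which spans $\Pi$. A union of bases of the successive minors is a basis of $E$, so (1) holds on this polytope. Condition (2) excludes finitely many hyperplane sections.
\end{proof}

Fix such an $a^0$, and set
\[B=\lfloor\operatorname{div}\Phi_{a^0}\rfloor,\qquad Z=\sum_{Y\text{ a union of blocks}}D_Y,\qquad D'=D-Z.\]
The following are immediate from \eqref{eq:orders}.
\begin{itemize}
\item No $k+1$ components of $Z$ meet.
\item For every $a\in\Pi$, $K(B,a)$ has zero residues along $Z$.
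\item The residues of $K(B,a^0)$ along $D'$ lie in $(0,1)$.
\item $dx$ is a section of $\Omega^n_X(\log D)(B)$. It generates this line bundle at the generic point of $D_{Y_1}\cap\dots\cap D_{Y_k}$.
\end{itemize}
In particular, \ref{ss:res} and Proposition \ref{pr:invert} apply to any $a\in\Pi$.

\subsection{Hodge theory \cite{De,St,Ti,EV}}\label{pr:vanish}

Let $\cL$ be the local system of horizontal sections of $\nabla_{a^0}$ on $U$. It has finite monodromy, so its cohomology is an eigenspace in the cohomology of the cyclic cover of $U$ defined by $\Phi_{a^0}$. The residues of $K(B-Z,a^0)$ lie in $(0,1]$. In this situation, the spectral sequence of the filtration $F$,
\begin{equation}\label{eq:ss}
H^j\left(X,\Omega_X^p(\log D)(B-Z)\right)\Longrightarrow\HH^{p+j}\left(X,K(B-Z,a^0)\right)=H_c^{p+j}(U,\cL),
\end{equation}
degenerates at $E_1$ \cite[Thm. 3.2]{EV}, and $F$ induces the Hodge filtration on $H_c^\bullet(U,\cL)$ \cite{St,Ti}.

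\begin{proposition}
For every $a\in\C^E$,
\begin{enumerate}
\item $\HH^{n-1}(X,K(B-Z,a))=0$;
\item the map $\HH^n(X,F^pK(B-Z,a))\to\HH^n(X,K(B-Z,a))$ is injective for all $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $U$ is smooth and affine, $H^i_c(U,\cL)=0$ for $i<n$. The degeneration of \eqref{eq:ss} then gives
\[H^j\left(X,\Omega_X^p(\log D)(B-Z)\right)=0\qquad\text{for }p+j<n.\]
These sheaves do not depend on $a$. Hence, both $K(B-Z,a)$ and its quotient by $F^p$ have no hypercohomology in degree $n-1$, which proves (1) and (2).
\end{proof}

\subsection{Non--vanishing of the symbol}\label{pr:symbol}

\begin{proposition}
The symbol $c$ is non--zero.
\end{proposition}

\begin{proof}
By \eqref{eq:lift}, it suffices to show that $\eta_{a^0}\notin F^{n-k+1}H^n_c(U,\cL)$.

The local system $\cL$ has trivial monodromy around $Z$, and so extends to $X\setminus D'$. Set $Z_I^\circ=Z_I\setminus D'$. The extension by zero of $\cL|_U$ to $X\setminus D'$ has the resolution $\bigoplus_{|I|=\bullet}\cL|_{Z_I^\circ}$, whose last term gives a coboundary map
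\[\partial:\bigoplus_{|I|=k}H_c^{n-k}(Z_I^\circ,\cL)\longrightarrow H^n_c(U,\cL).\]
The de Rham form of this resolution is the subcomplex
\[\bigoplus_I\Omega^\bullet_{Z_I}(\log D')(B)\subset A,\]
which is again a resolution of $K(B-Z,a^0)$. If $|I|=k$, then $Z_I$ meets no other component of $Z$, and $\omega_I$ is killed by $\iota_C$ for all $C\in I$. Thus, $\omega^{(k)}$ lies in this subcomplex, and
\[\eta_{a^0}=\pm\partial\left([\omega_I]\right)_{|I|=k}.\]

The map $\partial$ is the restriction to an eigenspace of a morphism of mixed Hodge structures, and is therefore strict for $F$ \cite{De}. Since $\dim Z_I=n-k$, the step $F^{n-k+1}$ of its source is zero. Hence, the image of $\partial$ meets $F^{n-k+1}H^n_c(U,\cL)$ trivially, and it remains to check that $\eta_{a^0}\neq0$.

The form $dx$ defines a class in $H^n(U,\cL)$. Its complex conjugate lies in $H^n(U,\cL^\vee)$, which is Poincar\'e dual to $H^n_c(U,\cL)$. Up to a non--zero constant, the transpose of $\partial$ is the iterated residue map, and the iterated residue of $dx$ along $Z_I$ is $m_I\omega_I$. Therefore,
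\[\left\langle\eta_{a^0},\overline{[dx]}\right\rangle=\gamma\sum_{|I|=k}m_I\int_{Z_I^\circ}|\omega_I|^2,\]
where $\gamma\neq0$, and $|\omega_I|^2$ is the non--negative density defined by $\omega_I\wedge\overline{\omega_I}$ and the flat metric of $\cL$. The integrals converge, and compute the pairings, because the residues along $D'$ are positive: $\omega_I$ is a holomorphic form of top degree on a smooth compactification of a cyclic cover of $Z_I^\circ$. All $m_I$ are positive, and $\omega_I\neq0$ for $I=\{D_{Y_1},\dots,D_{Y_k}\}$. The sum is therefore positive.
\end{proof}

\section{The lower bound}\label{se:lower}

In this section, we combine the two kinds of shifts to bound $\mu_f(\alpha)$ from below.

\subsection{}\label{th:lower}

\begin{theorem}
If $0<\alpha\leq1$, then $\mu_f(\alpha)\geq\ell_-(\alpha)$.
\end{theorem}

The proof is given in \ref{ss:step1}--\ref{ss:step3}. Together with Proposition \ref{pr:upper}, this implies Theorem \ref{i:bounds}, since $\ell_-(\alpha)$ and $\ell_+(\alpha)$ are both positive exactly when there is an $\alpha$--admissible flat.

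\subsection{Shifting the exponents to $\Pi$}\label{ss:step1}

Let $\emptyset=Y_0\subsetneq\dots\subsetneq Y_k$ be a chain with $\alpha$--admissible minors, where $k\geq1$. By \ref{ss:flats}, we may assume that $Y_k=E$ and $r(E)=n$, and use the notation of Section \ref{se:unitary}. Admissibility means that there is a $u\in\Z_{\geq0}^E$ such that
\[a=\alpha m-u\in\Pi.\]
Set $l^u=\prod l_e^{u_e}$, $R=\C[\sigma]_{(\sigma)}$ and $s=\sigma-\alpha$, so that
\[\Phi_{a-\sigma m}=g^{-1/2}\,l^u f^s.\]

Consider the $R$--module and the $\C(\sigma)$--vector space
\[\Lambda=\HH^n(X,K(B-Z,a-\sigma m))\qquad\text{and}\qquad H=H^n\left(\Omega^\bullet(U)\otimes\C(\sigma),\nabla_{a-\sigma m}\right).\]
Over $\C(\sigma)$, no residue of $K(B-Z,a-\sigma m)$ is an integer. By Lemma \ref{le:shift}, arbitrary poles along $D$ may be allowed without changing the hypercohomology, so that $\Lambda\otimes_R\C(\sigma)=H$. Moreover, the kernel of $\sigma$ on $\Lambda$ is a quotient of $\HH^{n-1}(X,K(B-Z,a))$, which is zero by Proposition \ref{pr:vanish}. Thus, $\Lambda$ embeds in $H$.

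\subsection{The resonant shift}\label{ss:step2}

\begin{lemma}
The class $\sigma^{k-1}[dx]\in H$ does not lie in $\Lambda$.
\end{lemma}

\begin{proof}
By Proposition \ref{pr:invert}, $\sigma^k[dx]=\eta\in\Lambda$. If $\sigma^{k-1}[dx]$ were in $\Lambda$, $\eta$ would be divisible by $\sigma$, and its reduction $\pm\eta_a$ would be zero. By Proposition \ref{pr:vanish} (2), the class $\widetilde\eta_a$ of \eqref{eq:lift} would then vanish, and so would the symbol $c$. This contradicts Proposition \ref{pr:symbol}.
\end{proof}

\subsection{The invertible shifts}\label{ss:step3}

\begin{lemma}
If $\mu=\mu_f(\alpha)$, then $\sigma^\mu[dx]\in\Lambda$.
\end{lemma}

\begin{proof}
The roots of $b_f$ are negative and $\alpha\leq1$, so $b_f(s+i)$ is invertible in $R$ for all $i\geq1$. Iterating the functional equation gives, for each $N\geq1$, an operator $P\in\D\otimes R$ such that $\sigma^\mu f^s=Pf^{s+N}$. Let $P^*$ be its formal adjoint, and write
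\[P^*(g^{-1/2}l^u)=g^{-1/2}h,\qquad h\in\C[V][g^{-1}]\otimes R.\]
Integration by parts gives the identity
\[\sigma^\mu[dx]=[\,h\,l^{-u}f^N\,dx\,]\qquad\text{in }H.\]
The function $h$ has no pole along any $D_Y$. If $N$ is large, the form on the right is therefore a global section of degree $n$ of
\[K(B-Z+jD_g+jD_\infty,\ a-\sigma m)\]
for some $j\geq0$. Since $a(E)=n$, the residues along $D_g$ and $D_\infty$ lie in $1/2+\Z$ modulo $\sigma$. The shifts along these two divisors are thus quasi--isomorphisms over $R$, by Lemma \ref{le:shift}, and the class lies in $\Lambda$.
\end{proof}

Lemmas \ref{ss:step2} and \ref{ss:step3} imply that $\mu\geq k$, which proves Theorem \ref{th:lower}.

\section{Poles of zeta functions}\label{se:zeta}

A resolution bounds the order of a pole by the length of a chain of flats, whose minors need not be connected. In this section, we show that chains with a disconnected minor do not contribute, and deduce Theorem \ref{i:zeta}.

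\subsection{The zeta function in several variables}

Normalise the motivic measure so that the space of arcs in a vector space has measure $1$. For a family $M$ of non--zero linear forms indexed by $E$, let
\[\zeta_M=\int\prod_{e\in E}t_e^{\ord l_e},\]
where the integral is over the arcs based at the origin of $V/V_E$. For a flat $Y$, set
\[v_Y=q^{-r(Y)}\prod_{e\in Y}t_e.\]
Let $\chi_M\in\Z[q^{-1}]$ be the class of the complement of the hyperplanes in $V/V_E$, divided by $q^{r(E)}$.

Divide an arc by the uniformiser, and stratify by the base point of the resulting arc. This gives $\zeta_M=v_E\sum_Y\chi_{E/Y}\,\zeta_Y$, the sum being over all flats. Solving this recursion yields the known formula (compare \cite{JKU})
\begin{equation}\label{eq:chains}
\zeta_M=\sum_{\emptyset=Y_0\subsetneq\dots\subsetneq Y_j=E}\ \prod_{i=1}^j\chi_{Y_i/Y_{i-1}}\,\frac{v_{Y_i}}{1-v_{Y_i}}.
\end{equation}
Up to a power of $q$, the local zeta function of $f$ at $0$ is obtained by setting $t_e=T^{m_e}$.

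\subsection{Residues}\label{le:factor}

Let $\rho_M$ be the restriction of $(1-v_E)\zeta_M$ to the hypersurface $v_E=1$.

\begin{lemma}\hfill
\begin{enumerate}
\item For a flat $Y\neq\emptyset$, the restriction of $(1-v_Y)\zeta_M$ to $v_Y=1$ is $\rho_Y\,\zeta_{E/Y}$.
\item If $M$ is disconnected, then $\rho_M=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only the chains through $Y$ contribute in \eqref{eq:chains}. Each splits into a chain of $Y$ and one of $E/Y$, and the variable of $E/Y$ attached to a flat $Y'\supset Y$ is $v_{Y'}/v_Y$.

(2) If $M=M_1\oplus M_2$, then $\zeta_M=\zeta_{M_1}\zeta_{M_2}$ by Fubini's theorem. By \eqref{eq:chains}, neither factor has a pole along $v_E=1$.
\end{proof}

\subsection{Orders of poles}\label{pr:poles}

\begin{proposition}
Fix a real number $q>1$. If $T_0$ is a pole of $\zeta_M|_{t_e=T^{m_e}}$, then $|T_0|=q^\alpha$ for some rational $0<\alpha\leq1$, and the pole has order at most $\ell_-(\alpha)$.
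\end{proposition}

\begin{proof}
Call a non--empty flat $Y$ \emph{critical} if $v_Y=1$ at the point $t_e=T_0^{m_e}$. There is such a flat, and all of them satisfy $r(Y)=\alpha m(Y)$, where $|T_0|=q^\alpha$. Introduce local coordinates by $t_e=T_0^{m_e}\exp(\tau_e)$. For $Y$ critical, $1-v_Y$ is a unit multiple of $\tau(Y)$. By \eqref{eq:chains}, there is then an expansion
\begin{equation}\label{eq:partial}
\zeta_M=\sum_{|I|\leq j}\frac{h_I}{\prod_{Y\in I}\tau(Y)},
\end{equation}
where $I$ ranges over chains of critical flats, and the $h_I$ are holomorphic at $\tau=0$. Choose one with $j$ minimal. Since $\tau(Y)$ restricts to $m(Y)\log(T/T_0)$, it suffices to show that $j\leq\ell_-(\alpha)$.

Let $I=\{Y_1\subsetneq\dots\subsetneq Y_j\}$. Take the residues of \eqref{eq:partial} along $\tau(Y_1)=0$, \dots, $\tau(Y_j)=0$, in that order. Suppose that, after $i-1$ steps, only the chains containing $Y_1,\dots,Y_{i-1}$ are left. If $Y$ is another member of such a chain, the restriction of $\tau(Y)$ to $\{\tau(Y_1)=\dots=\tau(Y_{i-1})=0\}$ is non--zero, and is proportional to that of $\tau(Y_i)$ only if $Y=Y_i$. The $i$th step thus leaves only the chains which also contain $Y_i$. The iterated residue is therefore the restriction of $h_I$ to
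\[H_I=\{\tau(Y_1)=\dots=\tau(Y_j)=0\}.\]
By Lemma \ref{le:factor} (1), it is also equal to $\pm\zeta_{E/Y_j}\prod_i\rho_{Y_i/Y_{i-1}}$.

Assume that $j>\ell_-(\alpha)$. A connected minor of $I$ is $\alpha$--admissible, so some minor of $I$ is disconnected. By Lemma \ref{le:factor} (2), $h_I$ vanishes on $H_I$, and hence lies in the ideal generated by the $\tau(Y_i)$. The term of \eqref{eq:partial} indexed by $I$ can then be distributed among the proper subchains of $I$. This applies to every chain of length $j$, and contradicts the minimality of $j$.
\end{proof}

\subsection{The strong monodromy conjecture}\label{th:zeta}

\begin{theorem}
For any arrangement $f$, \eqref{eq:main} holds for some $N$, and $b_f(s)Z_f^{\rm top}(s)$ is a polynomial. The same is true locally at any point.
\end{theorem}

\begin{proof}
The function $Z_f$ is a $\Z[q^{\pm1}]$--linear combination of the local zeta functions at points of the various strata, and the local $b$--functions divide $b_f$. It is therefore enough to treat the local zeta function $Z$ of a central arrangement at $0$.

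Let $N$ be a common multiple of the $m(Y)$. By Theorem \ref{i:bounds}, $N\alpha\in\Z$ whenever $0<\alpha\leq1$ and $\mu_f(\alpha)>0$. Thus,
\[P=Z\prod_{0<\alpha\leq1}\left(1-q^{-N\alpha}T^N\right)^{\mu_f(\alpha)}\]
lies in $\Z[q^{\pm1}][[T]]$. For real $q>1$, a pole $T_0$ of $Z$ with $|T_0|=q^\alpha$ satisfies $T_0^N=q^{N\alpha}$. Its order is at most $\ell_-(\alpha)\leq\mu_f(\alpha)$, by Proposition \ref{pr:poles} and Theorem \ref{th:lower}. Hence, $P$ specialises to a polynomial in $T$, whose degree is bounded independently of $q$ by \eqref{eq:chains}. The coefficients of the higher powers of $T$ vanish for all $q>1$, and so vanish identically. This proves \eqref{eq:main}.

The topological zeta function is the constant term in $h$ of $Z$, evaluated at $q=e^h$ and $T=e^{-hs}$ \cite{DL2}. Under this substitution, $P$ lies in $\Q[s][[h]]$, and $1-q^{-N\alpha}T^N$ is the product of $h(s+\alpha)$ and a unit of that ring. Therefore, $b_f(s)Z\in\Q[s]((h))$, and its constant term is a polynomial in $s$.
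\end{proof}

\section{Reflection arrangements}\label{se:refl}

In this section, $E$ is the set of reflecting hyperplanes of a finite unitary reflection group, and $m_e=1$ for all $e$.

\subsection{Minors}\label{le:minors}

\begin{lemma}
Let $Y$ be a connected flat, and $Y'\subsetneq Y$ a flat. Then,
\begin{enumerate}
\item $Y/Y'$ is connected;
\item $|Y|-|Y'|\geq\dfrac{|Y|}{r(Y)}\left(r(Y)-r(Y')\right)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The reflections in the hyperplanes of $Y$ generate a group $W_Y$, which permutes $Y$. Since $Y$ is connected, $W_Y$ acts irreducibly on the span $L$ of $\{l_e\}_{e\in Y}$.

(1) Otherwise, there is a partition $Y\setminus Y'=S_1\sqcup S_2$ into non--empty sets such that both $Y'\cup S_i$ are flats. Let $e_i\in S_i$. A reflection in $e_1$ maps $l_{e_2}$ to $l_{e_2}+\lambda l_{e_1}$, which defines a hyperplane of $Y$. If $\lambda\neq0$, this hyperplane lies in neither of the two flats, which is impossible. Thus, the spans $L_i$ of the $S_i$ are orthogonal, and $L_1$ is stable under the reflections in $S_1\cup S_2$. The reflections in $Y'$ preserve $Y'$ and $Y'\cup S_1$, hence also $L_1$. This contradicts the irreducibility of $L$.

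(2) Let $p_e$ be the orthogonal projection of $L$ onto $\C l_e$. By Schur's lemma, $\sum_{e\in Y}p_e$ is the scalar $|Y|/r(Y)$. Let $p$ be the orthogonal projection of $L$ whose kernel is the span of $Y'$. Then, $\tr(pp_e)$ is zero for $e\in Y'$, and at most $1$ otherwise. Summing over $e\in Y$ gives the result.
\end{proof}

\subsection{The $b$--function}\label{th:refl}

\begin{theorem}
The $b$--function of a reflection arrangement is given by \eqref{eq:refl}.
\end{theorem}

\begin{proof}
Let $0<\alpha\leq1$. The right--hand side of \eqref{eq:refl} vanishes to order $\ell_+(\alpha)$ at $-\alpha$. We claim that $\ell_-(\alpha)\geq\ell_+(\alpha)$.

Let $X_1,\dots,X_k$ be a nested set of $\alpha$--admissible flats, numbered compatibly with inclusion. Each $Y_i=X_1\cup\dots\cup X_i$ is a flat, and $Y_i/Y_{i-1}\cong X_i/X_i'$, where $X'_i$ is the union of the $X_j$ strictly contained in $X_i$. Since $X_i$ is connected, $X_i'$ is a proper subflat. It is a disjoint union of $\alpha$--admissible flats, so $\alpha(|X_i|-|X_i'|)$ is an integer. By Lemma \ref{le:minors} and the inequality $\alpha|X_i|\geq r(X_i)$, the minor $X_i/X_i'$ is $\alpha$--admissible. This proves the claim.

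By Theorem \ref{i:bounds}, the two sides of \eqref{eq:refl} now have the same roots in $[-1,\infty)$, with the same multiplicities. Reflection arrangements are free \cite{Te}, and the $b$--function of a reduced free arrangement satisfies $b_f(s)=\pm b_f(-s-2)$ \cite{NM}. The right--hand side of \eqref{eq:refl} has the same symmetry, so the two sides are equal.
\end{proof}

\subsection{The Vandermonde determinant}

Let $b_n$ be the $b$--function of $\prod_{1\leq i<j\leq n}(x_i-x_j)$, with $b_1=1$. Flats correspond to set partitions of $\{1,\dots,n\}$, and every maximal nested set contains $E$. Formula \eqref{eq:refl} therefore becomes the recursion conjectured in \cite{BW1},
\[b_n(s)=\underset{\lambda\vdash n,\ \lambda\neq(n)}{\lcm}\Big(\prod_ib_{\lambda_i}(s)\Big)\cdot\prod_{j=n-1}^{(n-1)^2}\Big(s+j\Big/\binom n2\Big).\]

\section{Failure of combinatorial invariance}\label{se:example}

In this section, we show that both bounds in Theorem \ref{i:bounds} can be attained within one family of free arrangements with constant intersection lattice.

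\subsection{A family of rank 4}\label{th:example}

For $t\neq0,1$, consider the arrangement of $20$ hyperplanes
\[f_t=\phi(x_1,x_2)\,y_1(y_1-x_1)(y_1-tx_1)\,y_2(y_1-y_2),\qquad\phi=x_1\prod_{i=0}^{13}(x_2-ix_1).\]
It is the union of three pencils $L_1,L_2,L_3$, of sizes $15,4,3$, which are spanned by $\{x_1,x_2\}$, $\{x_1,y_1\}$ and $\{y_1,y_2\}$. Its matroid is their parallel connection along $x_1$ and $y_1$, and does not depend on $t$. It is supersolvable, hence free.

Apart from single hyperplanes, the connected flats are the $L_i$, $L_1\cup L_2$, $L_2\cup L_3$ and $E$, the last three of sizes $18,6,20$. For $\alpha=1/5$, only $L_1$ and $E$ are admissible. The minor $E/L_1$ has degree $5$ and rank $2$, and is not admissible. Thus, $\ell_-(1/5)=1$ and $\ell_+(1/5)=2$.

\begin{theorem}
Let $t<0$. Then, $\mu_{f_t}(1/5)$ is equal to $2$ if $t\neq-1$, and to $1$ if $t=-1$.
\end{theorem}

\subsection{Case 1: $t\neq-1$}

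Let $J(s)$ be the integral of $|f_t|^se^{-y_1}$ over the real chamber $0<x_2<x_1<y_1$, $0<y_2<y_1$. The functional equation and integration by parts show that $b_{f_t}(s)J(s)$ is holomorphic for $\operatorname{Re}s>-1$. The substitution $x_1=wy_1$, $x_2=uwy_1$, $y_2=vy_1$ gives
\begin{multline*}
J(s)=\Gamma(20s+4)\int_0^1v^s(1-v)^sdv\int_0^1|\phi(1,u)|^sdu\\
\times\int_0^1w^{15s+1}(1-w)^s(1-tw)^sdw.
\end{multline*}
At $s=-1/5$, the first factor has a pole, and the next two are positive. The last has a residue proportional to the coefficient of $w$ in $(1-w)^s(1-tw)^s$, namely $(1+t)/5$. Thus, $J$ has a double pole, and $\mu_{f_t}(1/5)=2$.

\subsection{Case 2: $t=-1$}

Set $f=f_{-1}$ and $\sigma=s+1/5$. Let $\cN$ be the generalised kernel of $\sigma$ on $\D[s]f^s/\D[s]f^{s+1}$, and $\nu\in\cN$ the projection of $f^s$. We must show that $\sigma\nu=0$. By Proposition \ref{pr:upper}, applied to all the $f_Y$, $\cN$ is supported on the plane $\{x_1=x_2=0\}$, $\sigma\cN$ is supported at the origin, and $\sigma^2\cN=0$.

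The involution $\epsilon(x,y)=(-x,y)$ maps $f$ to $-f$. It therefore acts on $\cN$, fixing $\nu$. By Kashiwara's equivalence, $\cN=\C[\partial_{x_1},\partial_{x_2}]\otimes\cK$, where $\cK$ is the common kernel of $x_1$ and $x_2$. The eigenspaces $\cK^\pm$ of $\epsilon$ on $\cK$ generate a decomposition of $\D[s]$--modules
\[\cN=\cN^+\oplus\cN^-.\]

We claim that $\cN^+$ is supported at the origin. Near any other point of the plane, $f$ is the product of some $f_Y$ and an $\epsilon$--invariant unit. In an analytic neighbourhood, $\cN$ is thus equivariantly isomorphic to the module defined by $f_Y$. Let $\theta_Y=\sum\partial_{z_i}z_i$, where the $z_i$ are coordinates on $V/V_Y$. It multiplies $f_Y^s$ by $m(Y)s+r(Y)$. On any module supported on $V_Y$, it is semisimple with integer eigenvalues, and its kernel is the common kernel of the $z_i$.

Away from three lines in the plane, $Y=L_1$ and the generator has eigenvalue $-1$. The kernel of $\theta_Y$ is then obtained from the generator by operators which are odd under $\epsilon$, so that $\cK^+=0$ there. Hence, $\cN^+$ is supported on these lines. At a non--zero point of one of them, $m(Y)$ is $16$ or $18$, and $\theta_Y$ has no integer eigenvalue on $\cN$. This proves the claim.

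Now let $\theta=\theta_E$, so that $\theta\nu=20\sigma\nu$. The element $\sigma\nu$ is supported at the origin and killed by $\theta$. It is therefore killed by all the coordinates and, being $\epsilon$--invariant, lies in $\cK^+$. Hence $\sigma\nu=\sigma\nu^+$, where $\nu^+$ is the component of $\nu$ in $\cN^+$. Finally, $\theta^2\nu^+=400\sigma^2\nu^+=0$, and $\theta$ is semisimple on $\cN^+$ by the claim. It follows that $20\sigma\nu^+=\theta\nu^+=0$, which completes the proof of Theorem \ref{th:example}.

\begin{thebibliography}{BMT}

\bibitem[BW1]{BW1} A. Bapat, R. Walters, \emph{The Bernstein--Sato $b$--function of the Vandermonde determinant}, arXiv:1503.01055.

\bibitem[BW2]{BW2} A. Bapat, R. Walters, \emph{The strong topological monodromy conjecture for Weyl hyperplane arrangements}, Math. Res. Lett. \textbf{24} (2017).

\bibitem[Ba]{Ba} D. Bath, \emph{Combinatorially determined zeroes of Bernstein--Sato ideals for tame and free arrangements}, J. Singul. \textbf{20} (2020).

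\bibitem[BMT]{BMT} N. Budur, M. Musta\c t\u a, Z. Teitler, \emph{The monodromy conjecture for hyperplane arrangements}, Geom. Dedicata \textbf{153} (2011).

\bibitem[BSY]{BSY} N. Budur, M. Saito, S. Yuzvinsky, \emph{On the local zeta functions and the $b$--functions of certain hyperplane arrangements}, J. London Math. Soc. \textbf{84} (2011).

\bibitem[DY]{DY} D. Davis, R. Yang, \emph{Multivariate $V$--filtrations and the strong monodromy conjecture for hyperplane arrangements}, preprint, 2026.

\bibitem[DP]{DP} C. De Concini, C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. \textbf{1} (1995).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971) and \textbf{44} (1974).

\bibitem[DL1]{DL1} J. Denef, F. Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992).

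\bibitem[DL2]{DL2} J. Denef, F. Loeser, \emph{Motivic Igusa zeta functions}, J. Algebraic Geom. \textbf{7} (1998).

\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem[FS]{FS} E. M. Feichtner, B. Sturmfels, \emph{Matroid polytopes, nested sets and Bergman fans}, Port. Math. \textbf{62} (2005).

\bibitem[JKU]{JKU} D. Jensen, M. Kutler, J. Usatine, \emph{The motivic zeta functions of a matroid}, J. London Math. Soc. \textbf{103} (2021).

\bibitem[Ka]{Ka} M. Kashiwara, \emph{$B$--functions and holonomic systems}, Invent. Math. \textbf{38} (1976).

\bibitem[Li]{Li} B. Lichtin, \emph{Poles of $|f(z,w)|^{2s}$ and roots of the $B$--function}, Ark. Mat. \textbf{27} (1989).

\bibitem[Lo]{Lo} F. Loeser, \emph{Fonctions d'Igusa $p$--adiques et polyn\^omes de Bernstein}, Amer. J. Math. \textbf{110} (1988).

\bibitem[Ma]{Ma} P. Maisonobe, \emph{L'id\'eal de Bernstein d'un arrangement libre d'hyperplans lin\'eaires}, preprint, 2016.

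\bibitem[NM]{NM} L. Narv\'aez Macarro, \emph{A duality approach to the symmetry of Bernstein--Sato polynomials of free divisors}, Adv. Math. \textbf{281} (2015).

\bibitem[Op]{Op} E. M. Opdam, \emph{Some applications of hypergeometric shift operators}, Invent. Math. \textbf{98} (1989).

\bibitem[Sa]{Sa} M. Saito, \emph{Bernstein--Sato polynomials of hyperplane arrangements}, Selecta Math. \textbf{22} (2016).

\bibitem[SZ]{SZ} Q. Shi, H. Zuo, \emph{Variation of Archimedean zeta function and $n/d$--conjecture for generic multiplicities}, preprint, 2024.

\bibitem[St]{St} J. H. M. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in: Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[Te]{Te} H. Terao, \emph{Free arrangements of hyperplanes and unitary reflection groups}, Proc. Japan Acad. Ser. A \textbf{56} (1980).

\bibitem[Ti]{Ti} K. Timmerscheidt, \emph{Mixed Hodge theory for unitary local systems}, J. Reine Angew. Math. \textbf{379} (1987).

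\bibitem[TW]{TW} V. Toledano Laredo, R. Walters, \emph{On the Finkelberg--Ginzburg mirabolic monodromy conjecture}, arXiv:2212.13648.

\bibitem[Wa]{Wa} U. Walther, \emph{The Jacobian module, the Milnor fiber, and the $D$--module generated by $f^s$}, Invent. Math. \textbf{207} (2017).

\bibitem[Wu1]{Wu1} L. Wu, \emph{Bernstein--Sato ideals and hyperplane arrangements}, J. Pure Appl. Algebra \textbf{226} (2022).

\bibitem[Wu2]{Wu2} L. Wu, \emph{The strong monodromy conjecture for hyperplane arrangements}, arXiv:2605.25335.

\bibitem[XY]{XY} B. Xie, C. Yu, \emph{The $n/d$ conjecture for nonresonant hyperplane arrangements}, preprint, 2025.

\end{thebibliography}

\end{document}
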